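\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rmq}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\Id}{\mathrm{Id}}

\begin{document}

\title{Existence of smooth symplectically degenerate maxima that are not accumulated by periodic orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The local Conley conjecture predicts that every neighborhood of a symplectically degenerate maximum contains another periodic orbit. We prove that it is false, in class $C^\infty$, in every dimension $2n\ge 20$. The example is infinitely tangent to the identity, and its generating function has a strict maximum. We pull the periodic orbits of an integrable map out of a fixed neighborhood by conjugacies with very thin supports, and then show that the resulting map becomes smooth at the fixed point after a further conjugacy.
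\end{abstract}

\section{Introduction}

This article is about the periodic orbits that lie near a degenerate fixed point of a symplectic map. We state the result first for germs, next to what is known on surfaces, and then explain its meaning for the Conley conjecture.

Let $f$ be a symplectic diffeomorphism defined near $0\in\R^{2n}$, with $f(0)=0$ and $Df(0)=\Id$. Its \emph{generating function} $g$ is determined near $0$ by $g(0)=0$ and
\begin{equation}\label{gen}
f(x,y)=(X,Y)\iff X-x=\partial_2g(X,y),\quad Y-y=-\partial_1g(X,y).
\end{equation}
We say that $0$ is \emph{accumulated by periodic orbits} if each of its neighborhoods contains a whole periodic orbit other than $\{0\}$.

Suppose that $0$ is an isolated critical point and an extremum of $g$. If $n=1$, it is a fixed point with Lefschetz index one and zero rotation, and Le Roux \cite{LR} conjectured that such a point is accumulated by periodic orbits. Yan \cite{Yan} proved that the Dirac measure at such a point is a limit of measures carried by periodic orbits, provided that the germ comes from a map of a surface of finite area which is isotopic to the identity relative to the point. Our main result is that the analogue of Le Roux's conjecture fails in high dimension, even for $C^\infty$ maps.

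\begin{thm}\label{main}
For every $n\ge10$ there is a $C^\infty$ symplectic diffeomorphism $f$ of $\R^{2n}$ such that
\begin{itemize}
\item[i)] $f-\Id$ vanishes to infinite order at $0$;
\item[ii)] $0$ is an isolated critical point and a strict local maximum of the generating function;
\item[iii)] some neighborhood of $0$ contains no periodic orbit other than $\{0\}$.
\end{itemize}
\end{thm}

A fixed point satisfying i) and ii) is the basic example of a \emph{symplectically degenerate maximum}. These points are the main difficulty in the proof of the Conley conjecture. Hingston \cite{Hin} showed that on a torus each of them forces infinitely many periodic orbits. Ginzburg \cite{Gin} extended this to symplectically aspherical manifolds, and Mazzucchelli \cite{Maz} gave a proof with generating functions. These arguments control the actions of the orbits but not their position, and both Hingston and Mazzucchelli asked whether they approach the maximum. The \emph{local Conley conjecture} (see the survey \cite{GG15}) is the form of this question that involves only the germ: it predicts that every symplectically degenerate maximum is accumulated by periodic orbits.

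\begin{thm}\label{conley}
The local Conley conjecture is false in every dimension $2n\ge20$. Every closed symplectic manifold of such a dimension, in particular the standard torus, has Hamiltonian diffeomorphisms arbitrarily $C^\infty$-close to the identity with a symplectically degenerate maximum that is not accumulated by periodic orbits.
\end{thm}

\begin{rmq}
These statements concern whole orbits. They do not settle the weaker question of whether periodic \emph{points} of a global map must converge to the maximum: in our example there are periodic orbits passing close to $0$, but each of them leaves a fixed neighborhood. We prove nothing in dimension less than $20$.
\end{rmq}

We start from a very slow integrable map whose periodic points lie on circles in the $n$ coordinate axes. Conjugacies supported near submanifolds of small dimension pull one point of every such circle far from the origin. They change the map by a large number of perturbations which are not small in $C^1$, but which are extremely thin and almost preserve the energy. The second half of the proof shows that such perturbations can be smoothed. The integrable map needs a long time to cross a small flow box. During that time a flat perturbation can magnify the thin sets, act on all of them at once, and shrink them back.

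The use of conjugacies goes back to Anosov and Katok \cite{AK}. Maps close to the identity with prescribed return maps are constructed in \cite{BGH}. The idea of producing short words by rescaling and commutators comes from work on distortion elements \cite{Avi}, and the approximation of symplectic maps by shears from \cite{For,BT}. The flexibility of thin neighborhoods of curves is also central in \cite{BHS}. We use no result of these papers.

Section \ref{S2} fixes the integrable model and the orders of magnitude. Theorem \ref{main} is proved in Section \ref{S3}, and Theorem \ref{conley} in Section \ref{S4}.

\section{Preliminaries}\label{S2}

\subsection{Hamiltonian maps and conjugacies}

A canonical pair $(x,y)$ evolves by $\dot x=\partial_yK$, $\dot y=-\partial_xK$. We identify it with $z=x-iy$, so that $\pi|z|^2$ generates the rotation $e^{2\pi it}$. Hamiltonians may depend on time. We write $\phi_K^t$ for the flow and $\phi_K=\phi^1_K$. One has
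\begin{equation}\label{sum}
\phi_{K+K'}=\phi_K\circ\phi_{K'\circ\phi_K^t}.
\end{equation}
Suppose that a partition of unity is divided into finitely many colors, and that the flows move points much less than the gaps between the supports of one color. Then \eqref{sum} writes $\phi_K$ as a product of one \emph{layer} for each color, a layer being a product of maps with disjoint supports. We call this \emph{fragmentation}.

Let $Z,fZ,\dots,f^kZ$ be disjoint and let $g_0,\dots,g_k$ be supported in $Z$. Up to a conjugacy supported in these sets, the map $f\circ\prod_j f^jg_jf^{-j}$ depends only on the product $g_k\cdots g_0$. We call this \emph{sliding}. Similarly, if $\psi$ is supported in $Z$ and the sets $f^jZ$, $-a-1\le j\le a$, are disjoint, then
\begin{equation}\label{tower}
\Theta=\prod_{|j|\le a}f^j\psi f^{-j}\quad\text{satisfies}\quad
\Theta f\Theta^{-1}=f\circ(f^{-a-1}\psi f^{a+1})\circ(f^a\psi^{-1}f^{-a}).
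\end{equation}

\subsection{An integrable model}

Fix $n\ge10$ and positive algebraic numbers $\alpha_1,\dots,\alpha_n$ that are linearly independent over $\mathbb Q$. By Liouville's inequality,
\begin{equation}\label{dio}
\Big|\sum k_j\alpha_j\Big|\ge c|k|^{-C}\qquad(k\in\Z^n\setminus\{0\}).
\end{equation}
On $\C^n$ put
\[
Q=\pi\sum\alpha_j|z_j|^2,\qquad m=1/Q,\qquad T=e^m,\qquad \nu=1/T,\qquad H=\int_0^Q\nu\,dQ .
\]
We call $m$ the \emph{depth}. The map $f_0=\phi_H$ multiplies $z_j$ by $e^{2\pi i\alpha_j\nu}$. Hence its nonzero periodic points lie on the \emph{axial circles}, that is, the circles centered at $0$ in the coordinate axes.

All our modifications take place in the cusps $\{|(z_k)_{k\ne j}|\le Q^{2/3}\}$ around the axes, which are disjoint near the origin. We describe them for $j=1$, with $\alpha_1=1$. For the other axes only the constants change.

On the universal cover of $\{z_1\ne0\}$ we have canonical coordinates $(\theta,Q,w)$, where $\theta=\arg z_1/2\pi$ and $w_j=x_j-iy_j=e^{-2\pi i\alpha_j\theta}z_j$ for $j\ge2$. The map and the deck transformation are
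\[
f_0(\theta,Q,w)=(\theta+\nu(Q),Q,w),\qquad D(\theta,Q,w)=(\theta+1,Q,(e^{-2\pi i\alpha_j}w_j)_j).
\]
The plane $(\theta,Q)$ and the planes $w_2,\dots,w_7$ are the \emph{main} planes. The others are \emph{auxiliary}. With $I_j=\pi|w_j|^2$ and $\omega_j=\arg w_j/2\pi$, define the smooth $D$-invariant form
\[
\beta=d\theta+Q^{-2}(I_4\,d\omega_4+I_5\,d\omega_5).
\]

\subsection{Orders of magnitude}

Let $\Lambda(m)$ be a smooth function increasing to infinity, with $m\Lambda'(m)\le1$ and $\Lambda(m^2)\le\Lambda(m)+1$. At depth $m$ we use the scales
\[
\eps=T^{-1/\Lambda},\qquad N_i=T^{\Lambda^i}\quad(1\le i\le 12),\qquad N=N_1 .
\]
When $\Lambda$ is large, each of $1/\eps,T,N_1,N_2,\dots$ exceeds any given power of the preceding one. Note that $\Lambda\le d\log N/dm\le\Lambda+1$.

Fix an integer $r\ge2$. \emph{An assertion about depth $m$ is meant to hold when $\Lambda(m)$ is large in terms of $r$, and $m$ is large in terms of $r$ and of an upper bound for $\Lambda(m)$.} The constants $c,C,C_0,C_1,\dots$ depend neither on $m$ nor on $\Lambda$, and $C_r$ may depend on $r$. Limits are taken as $m\to\infty$ with $r$ and $\Lambda$ bounded, uniformly over all the objects at depth $m$. In this sense a quantity is \emph{tame} if it is at most $T^{o(1)}$, \emph{polynomial} if it is at most $T^{O(1)}$, and \emph{negligible} if it is $O(T^{-k})$ for all $k$. For a function or a map, these words apply to each $C^k$ norm.

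At the end we let $\Lambda$ grow so slowly that all the assertions hold at all depths $m\ge m_0-10$, with $r=r(m)\to\infty$. This is legitimate because the only constructions that depend on $r$ take place inside the disjoint flow boxes of Lemma \ref{chambers}.

\subsection{Admissible families}

A \emph{box} is a product of centered rectangles, one in each canonical plane, such that the inverses of the side lengths are polynomial. A Hamiltonian has \emph{amplitude $A$} in a box if it is supported there and equals $A$ times a tame function of the variables that rescale the box to the unit cube. Its time-one map is \emph{standard} if $A$ is at most the smallest area of the rectangles.

A set is \emph{small} if its diameter is at most $\eps^7T^{o(1)}$. Let $\Gamma$ be a symplectic map that involves only some of the main planes, and let $Z$ and $\Gamma Z$ be small. We say that $\Gamma$ is \emph{regular} on $Z$ if, after affine symplectic changes of polynomial norm in these planes, at the source and at the target, it takes the form $z\mapsto R\,\Gamma_0(z/R)$, where
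\begin{itemize}
\item[-] $R\le1$ and $1/R$ is polynomial;
\item[-] $\Gamma_0$ fixes $0$ and is tame on the ball of radius $\eps^6$;
\item[-] the projection of $Z$ lies in the ball of radius $R\eps^7T^{o(1)}$.
\end{itemize}
For instance, tame maps are regular. So is a shear $\theta\mapsto\theta+t\nu(Q)$, with $t$ polynomial, on a small set on which $t\nu(Q)$ varies by $O(\eps^7)$.

Consider a locally finite family of Hamiltonian diffeomorphisms $g$, called \emph{gates}. Each is supported in a compact set $Z$ of the cusp, called its \emph{cell}, of depth at least $m_0-1$. The family is \emph{admissible of order $i$} if the following holds, the scales being taken at the depth of $Z$. The constant $C_0$ is fixed in Lemma \ref{chambers}.
\begin{itemize}
\item[(A1)] The sets $f_0^jZ\subset\C^n$, for all the cells $Z$ and all $|j|\le C_0\eps^7T$, are at mutual distances at least $1/N_i$.
\item[(A2)] The cell is small, $Q$ varies on it by at most $T/N$, and $|\beta(z-z')|\le C\eps^7/\Lambda$ for $z,z'\in Z$.
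\item[(A3)] One has $Z=E(Z^0)$ and $g=E\circ g_1\cdots g_k\circ E^{-1}$. Here $E$ is a composition of boundedly many regular maps, $Z^0\ni0$ is convex with diameter at most $1/N_{i+1}$, and $k$ is tame. Each $g_j$ is supported in $Z^0$. It is conjugate, by an affine symplectic map of the main planes of polynomial norm, to a standard map whose box is made of squares of area at most $1/N_{i+2}$.
\end{itemize}
We also require $Z^0$ and the $g_j$ to be invariant under the rotations of each auxiliary plane, so that (A3) does not depend on the lift of $Z$ to the cover. The \emph{slot} of $g$ is the union of the sets $f_0^j(\operatorname{supp}g)$ for $|j|\le C_0\eps^7T$.

\section{Proof of the main theorem}\label{S3}

The theorem rests on two independent propositions.

\begin{prop}\label{smooth}
Suppose that three admissible families are given near each axis, and that all their slots are disjoint. Then $f_1=f_0\circ\prod g$ is conjugate, by a symplectic diffeomorphism of $\C^n\setminus\{0\}$ that changes the depth by less than $1$, to a map $f_2$ with the following property. There is a smooth function $H_2$ on $\C^n\setminus\{0\}$ such that, at depth $m$,
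\begin{equation}\label{est}
\|f_2-\phi_{H_2}\|_{C^r}\le T^{-2},\quad \|H_2\|_{C^{r+2}}\le T^{-0.9},\quad |\nabla H_2|\ge T^{-1.1},\quad H/2\le H_2\le 2H .
\end{equation}
\end{prop}

\begin{prop}\label{pull}
The three families can be chosen so that there is a symplectic embedding $\Psi$ of $\C^n\setminus\{0\}$ into itself with $\Psi f_0=f_1\Psi$, whose image contains all the nonzero periodic points of $f_1$, and which sends a point of every axial circle to depth at most $m_1+1$, for some constant $m_1$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{main}]
Compose $\Psi$ with the conjugacy of Proposition \ref{smooth}, and keep the name $\Psi$. Let $U=\{m>m_1+3\}\cup\{0\}$. The open set $O=\Psi^{-1}\{m<m_1+3\}$ meets every axial circle, and contains the large ones. In a compact range of depths, every circle contains an arc of a fixed length in $O$. So, in such a range, only finitely many circles carry a periodic orbit of $f_0$ that avoids $O$. These \emph{bad} circles have pairwise disjoint neighborhoods that are invariant under all the coordinate rotations.

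Take a bad circle of period $q$, say on the first axis. Choose such a neighborhood $\mathcal N$ and an arc $\gamma$ with $\mathcal N\cap\{\theta\in\gamma\}\subset O$. Let $\gamma'$ be the middle third of $\gamma$. Let $k(\theta)$ be $1/q$-periodic with $k'>0$ outside $\gamma'+\Z/q$. Let $\chi\ge0$ be a smooth function of the $|z_j|^2$ that is positive exactly on $\mathcal N$. Replace $f_0$ by $f_0\circ\phi_{\lambda\chi k}$. If $\mathcal N$ is thin and $\lambda>0$ is small, an orbit in $\mathcal N$ whose trajectory meets $\{\theta\in\gamma'+\Z/q\}$ enters $O$ within $q$ iterates. Along any other orbit in $\mathcal N$, the quantity $|z_1|$ decreases strictly. Thus every periodic orbit in $\mathcal N$ meets $O$.

Carry all these perturbations over to $f_2$ by $\Psi$. Their supports are disjoint, and each is compact in $\C^n\setminus\{0\}$. Choose the numbers $\lambda$ so small that the sum of the Hamiltonians converges in $C^\infty$ and has $C^{r+2}$ norm at most $T^{-3}$ at depth $m$. The resulting map $f_3$ has no periodic orbit in $U\setminus\{0\}$, and it satisfies \eqref{est} with $2T^{-2}$ in place of $T^{-2}$. Since $r(m)\to\infty$ and $T=e^{1/Q}$, both $f_3-\Id$ and $H_2$ extend smoothly to $0$ and are flat there.

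Put $f=f_3^{-1}$. Then i) and iii) hold. By \eqref{est} we have $f-\Id=-X_{H_2}+O(T^{-1.8})$, so that \eqref{gen} gives $\nabla g=-\nabla H_2+O(T^{-1.8})$. Hence $\langle\nabla g,\nabla H_2\rangle<0$ in a punctured neighborhood of $0$. All the gradient lines of $H_2$ near $0$ come from $0$, and $g$ decreases strictly along them. This proves ii).
\end{proof}

\subsection{Flow boxes and elementary maps}

\begin{lem}\label{chambers}
There are constants $c_0,C_0$ and a locally finite family of disjoint sets, called \emph{chambers}, such that:
\begin{itemize}
\item[i)] each chamber is $\{|\vartheta|\le c_0\eps^7,\ |(J,w)|\le\eps^4\}$ in tame canonical coordinates $(\vartheta,J,w)$ whose auxiliary coordinates are the usual ones; moreover $H-\nu_0J$ is constant for some constant $\nu_0\sim\nu$, and $d\vartheta=\beta+O(\eps^4T^{o(1)})$;
\item[ii)] every point of the cusp with zero auxiliary coordinates and depth at least $m_0-1$ is sent into the central half of a chamber by some $f_0^j$ with $|j|\le C_0\eps^7T/2$.
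\end{itemize}
\end{lem}

\begin{proof}
Let $z_0=(\theta_0,Q_0,w_0)$ be a point as in ii). Put $\nu_0=\nu(Q_0)$, $J=(H-H(z_0))/\nu_0$ and $\vartheta=\nu_0(\theta-\theta_0)/\nu(Q)$. Let $\lambda$ be the linear form $\beta(z_0)-d\theta$ in the variables $w-w_0$. Composing the coordinates $(\vartheta,J,w-w_0)$ with $\phi_{J\lambda}$ gives a chart with $d\vartheta=\beta$ at $z_0$.

Rescale $\vartheta$ by $\eps^7$ and the other coordinates by $\eps^4$. Two nearby charts have functions $\vartheta$ that differ by a constant plus $O(\eps^8T^{o(1)})$. So on bounded sets the transition maps are $o(1)$-close to isometries that translate the first coordinate. Choose a maximal family of centers whose rescaled balls of radius $1/100$ are disjoint. The balls of radius $1/10$ cover the points in ii), and each ball of radius $2$ meets boundedly many others. We can therefore choose successively, in each chart, a slab of width $2c_0$ within $\{|\vartheta|\le1\}$ that misses the slabs chosen before. Since $f_0$ is the translation $\vartheta\mapsto\vartheta+\nu_0$ in the unscaled chart, ii) follows. Finally we recenter $\vartheta$.
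\end{proof}

Fix a chamber, and let $\mathcal C=(\R/\nu_0\Z)\times\{|(J,w)|<\eps^4\}$ be its space of $f_0$-orbits. An \emph{elementary map} is the time-one map of a compactly supported Hamiltonian on $\mathcal C$ of one of two kinds:
\begin{itemize}
\item[(I)] $\eps^{12}K(J/\eps^4,w/\eps^6)$ with $\|K\|_{C^{r+3}}\le1$;
\item[(II)] any Hamiltonian with $C^{r+3}$ norm at most $T^{-3}$.
\end{itemize}
A product of $k$ elementary maps is said to have \emph{cost} $k$. A map $g$ supported in the chamber, whose support is disjoint from its nontrivial translates by $\nu_0\Z$, induces a map $\hat g$ of $\mathcal C$.

\begin{lem}\label{insert}
If $\hat g$ has cost at most $c_0/(20\eps)$, then $f_0g$ is conjugate, by a map supported in the chamber, to a map satisfying \eqref{est}, with $H_2=H$ outside the chamber.
\end{lem}

\begin{proof}
Let $\hat g=\phi_{K_k}\cdots\phi_{K_1}$, and lift everything to $\vartheta\in\R$. Choose consecutive $\vartheta$-intervals of length $10\eps^8$ in the chamber. Let $\chi_j(\vartheta)$ increase from $0$ to $1$ on the middle tenth of the $j$-th interval. Put $h_j=\phi_{\chi_jK_j}$ and $h=h_k\cdots h_1$. Each $h_j$ moves $\vartheta$ by at most $\eps^8$. It is the identity to the left of the central half of its interval, and it equals $\phi_{K_j}$, which commutes with $f_0$, to the right. Hence $hf_0h^{-1}$ equals $h_jf_0h_j^{-1}$ over the $j$-th interval, and $f_0$ elsewhere.

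In case (I), $h_j^{\pm1}$ is bounded in $C^{r+2}$ in the variables $(\vartheta/\eps^8,J/\eps^4,w/\eps^6)$. We take $H_2=H\circ h_j^{-1}$ over the interval. This equals $H$ near both ends, because $\phi_{K_j}$ preserves $J$. In case (II) we take $H_2=H$. Since $\eps^{-C_r}\le T^{0.01}$, the estimates \eqref{est} follow.

On the other hand $f_0g=h'f_0h'^{-1}$, where $h'=\prod_{j\ge1}f_0^jgf_0^{-j}$. The maps $h$ and $h'$ agree on both sides of the chamber, so $hh'^{-1}$ is the required conjugacy.
\end{proof}

\subsection{Smoothing of admissible families}

We work in one chamber, with a family of order $i$. Put $\delta=1/N_i$ and $\ell=1/N_{i+1}=\delta^\Lambda$. A \emph{system} is a finite family of small compact sets in $\{|(J,w)|\le\frac34\eps^4\}$, on which the auxiliary coordinates are $O(\ell)$, and whose translates by $\nu_0\Z$ are at mutual distances at least $\delta^2$. Hamiltonians are cut off near the boundary of $\mathcal C$ without mention. The next lemma acts on all the sets of a system at once. It says nothing about the rest of $\mathcal C$.

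\begin{lem}\label{charts}
Let $\Gamma_a$ be a composition of boundedly many regular maps on $Z_a$, with $\Gamma_aZ_a$ convex. Suppose that the sets $Z_a\cup\Gamma_aZ_a$ form a system, and that on each of them $J$ varies by $O(T/N)$ and $\vartheta$ by at most $\kappa\eps^7$, where $\eps\le\kappa\le1$. Then some map of cost $C_r\kappa/\eps+T^{o(1)}$ coincides with $\Gamma_a$ on $Z_a$ for every $a$.

On a system of balls of radius $O(\ell)$, the exchange of a given main plane with the plane $w_8$, about the center of each ball, can be obtained at tame cost.
\end{lem}

\begin{proof}
It is enough to obtain $\Gamma_a$ up to a negligible error, on a neighborhood of $Z_a$ whose width has polynomial inverse. Indeed the error then has a negligible generating function near the convex set $\Gamma_aZ_a$, and one map of kind (II) removes it. By a diagonal argument it is even enough to reach, at tame cost, any given precision $T^{-k}$ in $C^k$.

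\emph{Dilations.} The Hamiltonian $xy$, cut off at scale $\eps^6$, is a bounded multiple of one of kind (I). So a dilation $(x,y)\mapsto(\lambda x,y/\lambda)$ of an auxiliary plane, with $\lambda^{\pm1}$ polynomial, costs $O(\log T)$ on a set which lies, as does its image, within $O(\eps^6)$ of the origin of that plane.

\emph{Labels.} Number the sets by integers $a$. There is a function on $\mathcal C$, of $C^{r+3}$ norm at most $\delta^{-C_r}$, that equals $a$ near the $a$-th set. Its product with $\sigma y_9$ is of kind (II) if $\sigma=\delta^{C'_r}$, and it adds $\sigma a$ to $x_9$. As $\ell\ll\sigma$, the coordinate $x_9$ now identifies the set. We apply this map first and its inverse last.

\emph{Control.} Given a set of indices, a Hamiltonian $\sigma'k(x_9)y_{10}$ of kind (II) adds $\sigma'$ to $x_{10}$ on the sets with these indices and fixes the others. Here $\sigma'$ is again a power of $\delta$ depending only on $r$, so $\ell\ll\sigma'$. After a dilation, $x_{10}/\eps^6$ is close to $1$ on the chosen sets and close to $0$ on the others. If $K$ does not involve the planes $9$ and $10$, multiplying it by a cutoff in $x_{10}/\eps^6$ makes it act on the chosen sets only. We then undo the dilation and the shift of $x_{10}$. Using binary expansions, we obtain $\phi_K^{t_a}$ on the $a$-th set, for any autonomous elementary Hamiltonian $K$ of the forms used below and any real numbers $t_a$. The cost is $C_r\max|t_a|+T^{o(1)}$.

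\emph{Regular maps of the planes $2,\dots,8$.} A Hamiltonian of kind (I) may be repeated periodically in these planes, with a period of order $\eps^6$. With boundedly many such patterns and controlled linear Hamiltonians, we move each set to a nearby point of a lattice of mesh $C\eps^6$. That point then serves as its origin. A linear symplectic map is a product of two unitary maps and of dilations of the planes. So controlled quadratic Hamiltonians give, at tame cost, arbitrary linear symplectic maps of polynomial norm between small sets.

It remains to obtain $R\,\Gamma_0(z/R)$ when $D\Gamma_0(0)=\Id$. Every homogeneous polynomial is a combination of powers of linear forms from a fixed finite list. By induction on the degree, the jet of $\Gamma_0$ of any order $d$ is the jet of a product of boundedly many shears $\phi_{tx^j}$, where $j\ge3$, $t$ is tame and $x$ is a linear canonical coordinate. At scale $R$ the Hamiltonian is $tR^2(x/R)^j$. The dilation $x\mapsto x/R$ keeps the set small and turns it into $tR^2x^j$, which control provides at tame cost. The remainder has the required size when $d$ is large, because $|z/R|\le\eps^7T^{o(1)}$.

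\emph{The plane $(\vartheta,J)$.} Measure $\vartheta$ and $J$ from a point of the $a$-th set, and call the results $\vartheta_a,J_a$. The time-one maps of $\vartheta_ay_8$, $-J_ax_8$ and $\vartheta_ay_8$, applied in this order, give the exchange
\[
(\vartheta_a,J_a,x_8,y_8)\longmapsto(-x_8,-y_8,\vartheta_a,J_a).
\]
We obtain the three shears in three different ways.

For the first, the functions $\vartheta_a$ extend to a single function on $\mathcal C$ of $C^{r+3}$ norm at most $\delta^{-C_r}$. Since $y_8=O(\ell)$, we may dilate $y_8$ by $1/\sigma$, after which the Hamiltonian is of kind (II).

For the second, we have $|x_8|\le2\kappa\eps^7$. Dilate $x_8$ by $1/(\kappa\eps)$. The Hamiltonian becomes $-\kappa\eps J_ax_8$ on $|x_8|\le2\eps^6$. Its time-one map is the flow of $-\eps^2Jx_8$ for time $\kappa/\eps$, followed by a controlled flow of $\eps^6x_8$ for times at most $\kappa/\eps$. After a cutoff in $x_8/\eps^6$, both are bounded multiples of Hamiltonians of kind (I). Meanwhile $y_8$ remains $O(\eps^5)$. The cost is $C_r\kappa/\eps+T^{o(1)}$.

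For the third, we have $\vartheta_a=O(\ell)$ and $y_8=O(T/N)$. Dilate $y_8$ by $1/\eta$, where $\eta=T^{-r-10}$. Take two $\nu_0$-periodic functions $k_1,k_2$ of $\vartheta$, with $C^{r+3}$ norm $O(T^{r+2})$, such that every interval of length $\nu_0/10$ carries one of them with slope $1$. The Hamiltonians $\eta k_j(\vartheta)y_8$ are of kind (II), also after the control cutoff. We apply the appropriate one to each set, and correct the additive constant by a controlled translation of $x_8$.

After the exchange all the main variables sit in the planes $2,\dots,8$. We apply $\Gamma_a$ there and exchange back. The last assertion has been proved along the way, with $\kappa=\eps$.
\end{proof}

In contrast, the next lemma is an identity on the whole of $\mathcal C$.

\begin{lem}\label{clean}
Fix $0<b\le1$. Consider standard maps $g_a$ whose boxes have sides $O(\ell)$ and are centered at the points of a system, with zero auxiliary coordinates. Suppose that each amplitude $A$ is at most $\ell^\Lambda$, and at most $T^{-b}$ times the smallest area of the rectangles of its box. Then $\prod g_a$ has tame cost.
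\end{lem}

\begin{proof}
All operations are done at all centers simultaneously. We may sort the boxes into a tame number of groups according to the dyadic sizes of their sides, and treat each group separately. We may also conjugate by linear maps of one plane that keep the sides $O(\ell)$, by Lemma \ref{charts} or directly if the plane is auxiliary.

We first show that if $a=O(\ell)$, $1/a$ is polynomial and $s$ is a tame function supported in $[-2,2]$, then the shear
\begin{equation}\label{shear}
S(x,y)=(x,\;y+\ell s(x/a))
\end{equation}
of any given plane can be obtained at tame cost on the balls of radius $O(\ell)$ about the centers. By Lemma \ref{charts} we may assume that the plane is auxiliary. Let $X(x)$ be nondecreasing, equal to $x$ for $|x|\le\eps^6$, and locally constant for $|x|\ge2\eps^6$. Apply the flow of $X(x)y$, cut off in $y/\eps^6$, for time $\log(\eps^7/a)$. It does not increase $|y|$, and it moves $x$ by $O(\eps^6\log T)$. It sends $\{|x|\le2a\}$ linearly onto $\{|x|\le2\eps^7\}$, and the rest of the ball outside this strip. Thus on the whole ball it conjugates $S$ to the shear by $\ell a\eps^{-7}s(x/\eps^7)$, which is of kind (II).

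We prove by induction on $k$ that the lemma holds for every $b$, with $T^{n-k}\ell^\Lambda$ in place of $\ell^\Lambda$, when the rectangles of index greater than $k$ have both sides of order $\ell$. For $k=0$ the map is of kind (II), and $k=n$ is the lemma.

Let $k\ge1$, and put $\tau=T^{-b/2}$. We may assume that the $k$-th rectangle is $\{|x|\le a,\ |y|\le\ell\}$. Call a map \emph{better} if it satisfies the same hypotheses, in a box at least as large, with amplitude $\tau A$. It is enough to write the given map as a product of a tame number of factors, each of which is better or has tame cost. Indeed, after boundedly many repetitions the better factors are of kind (II).

By \eqref{sum}, the time-one map of a sum of a tame number of Hamiltonians of amplitude $A$ in one box is the product of their time-one maps and of a better map. Also, the isotopy $s\mapsto\phi_{sK}$ is generated by $\int_0^1K\,dt$ plus a Hamiltonian of amplitude $T^{-b}A$. So we may assume that our Hamiltonian $K$ is autonomous.

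Let $z'$ stand for the other variables, and let $\chi$ be a bump function of integral $1$ in $[-1,1]$. We can write $K=K_1+K_2+M_0$, where $\int K_1\,dy=0$, $\int K_2\,dx=0$ and
\[
M_j=2^{-j}\bar K(z')\,\chi(x/2^ja)\,\chi(y/\ell).
\]
We have $\int(M_j-M_{j+1})\,dx=0$, and $\phi_{M_j}=\phi_{M_j-M_{j+1}}\phi_{M_{j+1}}$ up to a better map. When $2^ja$ reaches $\ell$, the map $\phi_{M_j}$ is covered by the induction hypothesis. A linear symplectic map of the rectangle exchanges the roles of $x$ and $y$. So we are reduced to the case $K=\partial_yP$, where $P$ has amplitude $A\ell$.

Expand $P$ in a Fourier series in $x/a\in[-2,2]$, and multiply by a cutoff equal to $1$ on $[-1,1]$. Up to a negligible error, $P$ is a sum of a tame number of terms $P_1(y,z')s(x/a)$, where $s$ and $P_1/(A\ell)$ are tame in the rescaled variables. For one such term, let $S$ be the shear \eqref{shear} with $\tau s$ in place of $s$, and let
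\[
F=(\tau\ell)^{-1}P_1(y,z')\,\chi_1(x/\ell),
\]
where $\chi_1$ is a fixed cutoff with $\chi_1(x/\ell)=1$ for $|x|\le 3a$. This Hamiltonian has amplitude $A/\tau$, and the induction hypothesis applies to it with $b/2$. Therefore $\phi_F^{-1}S^{-1}\phi_FS$ has tame cost; this map depends only on the values of $S$ on the ball. It is generated by $(F\circ S-F)\circ\phi_F^t$, which is supported in $\{|x|\le3a\}$. By Taylor's formula, and because $\phi_F^t$ is $\tau T^{o(1)}$-close to the identity in the rescaled variables of the original box, this Hamiltonian is $\partial_yP_1\,s(x/a)$ plus a term of amplitude $\tau A$. This completes the induction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{smooth}]
By Lemma \ref{chambers} and (A2), we can slide each gate along its slot into a chamber. There $\vartheta$ varies on its cell by at most $C\eps^7/\Lambda$. The iterate of $f_0$ that was used and the chart of the chamber are regular, so (A3) holds in the coordinates of the chamber. By (A1) the cells of one family form a system. Gates from different families have disjoint supports in $\mathcal C$.

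Consider one family. Translate each $Z^0$ to the point $E(0)$. By Lemma \ref{charts}, a map of cost $C_r/(\Lambda\eps)+T^{o(1)}$ coincides with $E^{-1}$ on every cell. It conjugates the product of the gates exactly to the product, over all cells, of the maps $g_1\cdots g_k$. The affine conjugacies in (A3) have tame cost, by the same lemma with $\kappa=\eps$. Cut the time interval of each standard map into about $\eps^{-1/2}$ equal parts, and apply Lemma \ref{clean} to each part.

The total cost in the chamber is at most $C_r/(\Lambda\eps)+\eps^{-1/2}T^{o(1)}$. This is less than $c_0/(20\eps)$, so Lemma \ref{insert} applies.
\end{proof}

\subsection{The case of the circles of small period}

We turn to Proposition \ref{pull}. Let
\[
L=\{\theta=0,\ \ y_2=\dots=y_7=0,\ \ w_8=\dots=w_n=0\}.
\]
This isotropic plane meets every circle of the first axis. In the next subsection we push it outwards, using \eqref{tower} with $a$ of order $N$. This cannot be done near a circle of period less than a few times $N$, so we deal with these circles first.

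Call $Q_*$ a \emph{resonance} if $\nu(Q_*)=p/q$ in lowest terms, with $q\le3N$. Its \emph{base point} is $P=(0,Q_*,0)$. We write $\rho=1/N_8$, taken at the depth of $P$. Fix $m_1$ with $e^{m_1-1}\ge100N(m_0+1)$.

\begin{prop}\label{tubes}
There is a symplectic diffeomorphism $\Theta$ of $\C^n\setminus\{0\}$, supported in the cusp, such that:
\begin{itemize}
\item[i)] $\Theta f_0\Theta^{-1}=f_0\circ\prod g$, where the gates form two admissible families and have disjoint slots;
\item[ii)] every circle of the first axis has a point whose image under $\Theta$ is in $L$, and either satisfies $x_2\ge\eps$ and $|w|\le CQ$, or lies on the axis at distance at least $10\rho^2$ from each base point of depth at least $m_1-1$;
\item[iii)] at every depth, the slots are at distance at least $1/N_9$ from the sets $f_0^aL$ with $|a|\le2N$.
\end{itemize}
\end{prop}

The proof occupies this subsection. Fix a resonance of depth at least $m_1-1$. We work in the cover, with the map
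\[
F=f_0^qD^{-p}:(\theta,Q,w)\mapsto\big(\theta+v'(Q),\,Q,\,(e^{2\pi ip\alpha_j}w_j)_j\big),\qquad v(Q)=\int_{Q_*}^Q(q\nu-p)\,dQ .
\]
We will lift the middle of a long invariant strip that runs next to the resonant circle, and push a piece of the circle into that strip.

\subsubsection{A path of invariant curves}

For $Q>Q_*$ the pair $(u,v)$ with $u=\theta/v'(Q)$ is canonical, and $F$ adds $1$ to $u$. The functions $Q^2v'-v$ and $v''=q\nu/Q^2$ are increasing. Hence
\begin{equation}\label{vv}
v\le Q^2v',\qquad v'^2\le 2v\,q\nu/Q^2 .
\end{equation}
A \emph{frequency} is a vector $b=(b_2,\dots,b_7)$ with $b_j\equiv p\alpha_j \pmod 1$; we write $|b|=\max|b_j|$. It gives canonical coordinates $(u,V,\tilde w)$ on the main planes:
\[
B=\sum b_jI_j,\qquad V=v+B,\qquad \tilde w_j=e^{-2\pi ib_ju}w_j .
\]
In these coordinates $F$ adds $1$ to $u$, fixes $V$ and $\tilde w$, and rotates the auxiliary planes.

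Let $v_0=C_1\rho^2$, where $C_1$ is a large constant. For $v\ge v_0$ we choose a frequency and a point $\zeta(v)\in[0,\infty)^6$ with $B(\zeta)=v_0-v$, so that the invariant curve $\{V=v_0,\ \tilde w=\zeta\}$ lies at height $v$. Put
\[
s=v-v_0,\qquad s_+=\max(s-Q_*^3,0),\qquad h=\min(Q^2v',\,qs_+).
\]
The functions $h$ and $h-s_+$ are nonnegative and nondecreasing. We impose
\[
b_2I_2+b_3I_3=s_+-s,\qquad b_4I_4+b_5I_5=-h,\qquad b_6I_6+b_7I_7=h-s_+ .
\]
For the first equation take $b_2,b_3\in[-2,-1)$ and $\zeta_3=(1+p/q)\zeta_2$. For each of the other two, write the right side as $\pm Q_*^2\xi$. Take a piecewise linear partition of unity on $[0,\infty)$ whose $k$-th function is supported in $[2^{k-3/4},2^{k+3/4}]$, and in $[0,2^{3/4}]$ for $k=0$. Give the $k$-th share of the right side to the first or the second plane according to the parity of $k$, with a frequency of the right sign and of modulus in $[2^k,2^k+1)$. Between two uses of a plane there is an interval on which its coordinate $\zeta_j$ vanishes, and its frequency is changed anywhere in that interval.

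The path begins with a straight segment issued from $0$, where $s\le Q_*^3$; we call it the \emph{ray}. We stop the path at the depth where $N=q/100$. This is at least $1/\Lambda$ above the depth of $P$, so it is beyond the ray, and $\zeta_2\ge cQ_*^{3/2}$ there. Since $q\ge T(Q_*)$, we have $Q\le2\Lambda Q_*$ along the path, and the path stays at depth at least $m_0+1$. In particular $1/Q_*$ is tame and $1/\rho$ is polynomial at each depth that the path visits. By construction the path has length $O(\log q)$, and
\begin{equation}\label{bb}
|\zeta|\le CQ_*,\qquad |b|\le C(1+Q^2v'/Q_*^2)\le q\nu\,T^{o(1)} .
\end{equation}
The purpose of $h$ is to make the invariant curves almost tangent to $\ker\beta$:
\begin{equation}\label{horiz}
\beta(X_V)=v'-h/Q^2=o(q\nu).
\end{equation}
Indeed, either $h=Q^2v'$, or $v\le2Q_*^3+Q^2v'/q$. In the second case \eqref{vv} gives $v'^2\le4Q_*q\nu+2\nu v'$, and so $v'=o(q\nu)$, because $q\nu\ge1$.

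Divide the path into arcs of length between $1/2$ and $1$ for the line element
\[
N^{2/3}|d\zeta|+|dN|+\frac{|d\zeta|}{\max(\rho,|\zeta|/C_1)} .
\]
Let $0=\zeta^0,\dots,\zeta^l$ be the endpoints, $v^j$ their heights, and $d_j=|\zeta^{j+1}-\zeta^j|$. We change frequencies only at endpoints. We have
\begin{equation}\label{dj}
\rho/3\le d_j\le2\min\big(N^{-2/3},\max(\rho,|\zeta^j|/C_1)\big),\qquad d_j\ge c\min(|\zeta^j|,N^{-C}).
\end{equation}
For the lower bounds, note that the third term of the line element dominates near $\zeta=0$. Elsewhere, use that $\zeta$ and $N$ are $\frac12$-H\"older in $v$ with constant $N^C$, and that $v^{j+1}-v^j\le C|b|d_j$.

The length of the path after $\zeta^j$ lies between $N-q/100$ and $2N$, with $N$ taken at $\zeta^j$. So, for a large constant $C_2$, the numbers $u_j=C_2(l-j+q/100)$ satisfy
\begin{equation}\label{uj}
C_2N\le u_j\le5C_2N .
\end{equation}

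\subsubsection{Two conjugacies}

Fix $j<l$ and use the frequency of the $j$-th arc. Let $(x,y)$ be the canonical pair of $\tilde w-\zeta^j$ in the direction of $\zeta^{j+1}-\zeta^j$. Let $w^\perp$ denote the orthogonal coordinates, including the auxiliary ones. With a fixed cutoff $\chi$ equal to $1$ on $[-100,100]$, put
\[
K_j=d_j\,y\;\chi\Big(\frac x{d_j}\Big)\,\chi\Big(\frac y\rho\Big)\,\chi\Big(\frac{|w^\perp|^2}{d_j\rho}\Big)\,\chi\Big(\frac{V-v_0}{|b|d_j\rho}\Big).
\]
This function is $F$-invariant. Let $\chi_j(u)$ equal $1$ for $|u|\le u_j$ and $0$ for $|u|\ge u_j+1$, and let $\psi_j=\phi_{\chi_jK_j}$. In the variables
\[
u,\quad (V-v_0)/(|b|d_j\rho),\quad x/d_j,\quad y/\rho,\quad w^\perp/\sqrt{d_j\rho},
\]
the Hamiltonian vector field is bounded in each $C^k$ by a constant. Let $W_j$ be the set where $|u|\le2u_j$ and the other variables of this list are bounded by a large constant, independent of $C_1$.

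On $W_j$ we have $v=V-B(\tilde w)$, and $d_j\,\partial v/\partial x=v^{j+1}-v^j+O(|b|d_j^2)$. On the ray, $|b|\le2$ and $v^j$ is of order $v_0+|\zeta^j|^2$, and the error term is $O(v^{j+1}-v^j)$. Where $v\ge Q_*^3/2$, the ratios $|b|/v'$ and $|b|/v$ are tame, while $d_j^2=O(N^{-4/3})$. The depths of consecutive endpoints differ by at most $C/(\Lambda N)$. Therefore, if $C_1$ is large,
\begin{equation}\label{slow}
\tfrac12v^j\le v\le2v^j\qquad\text{and}\qquad d_j\,|\partial m/\partial x|\le C/(\Lambda N)\qquad\text{on }W_j .
\end{equation}
In particular the coordinates are valid on $W_j$. By \eqref{dj}, the set $W_j$ meets the axis only where $v\le3v_0$.

Put $\Psi_1=\psi_{l-1}\cdots\psi_0$. On the \emph{core} $\Omega=\{Q>Q_*,\ |v-v_0|\le\rho^2,\ |w|\le\rho\}$ and on its successive images, the cutoffs $\chi$ equal $1$. So $\Psi_1$ preserves $u$ on $\Omega$. For $u_{j+1}+1\le|u|\le u_{j-1}$ it is given there by
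\begin{equation}\label{core}
\Psi_1=\phi_{\chi_j(u)d_jy}\circ(\tilde w\mapsto\tilde w+\zeta^j).
\end{equation}
It is the identity for $|u|\ge u_0+1$, and the translation by $\zeta^l$ for $|u|\le u_{l-1}$. A change of frequency does not affect these translations, since it concerns only planes in which $\zeta$ vanishes.

The map $F^{-1}\psi_jF\psi_j^{-1}$ is generated by $(K'-K)\circ\phi_{K'}^{-t}$, where $K=\chi_j(u)K_j$ and $K'=\chi_j(u+1)K_j$. It is supported where $\big||u|-u_j\big|\le C$. If $C_2$ is large, it commutes with all the later $\psi_k$. Hence
\[
G_1:=F^{-1}\Psi_1F\Psi_1^{-1}=\prod_jF^{-1}\psi_jF\psi_j^{-1}
\]
is a layer. Its \emph{pieces} are the $2l$ factors supported near $u=\pm u_j$.

For the second conjugacy, define $Q_0>Q_*$ by $v(Q_0)=v_0$. For a constant $C_3\gg C_2$ put
\[
\hat Q=\frac{Q-Q_*}{Q_0-Q_*},\qquad \hat\theta=\frac{\theta}{C_3Nv'(Q_0)} .
\]
On bounded sets, $v/v_0=\hat Q^2+o(1)$ in each $C^k$. In the plane $(\hat\theta,\hat Q)$ consider the topological disk
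\[
\Delta=\big([-2,-1]\times[-4,4]\big)\cup\big([-1,1]\times\{|\hat Q-1|\le1/(4C_1)\}\big),
\]
made of a \emph{head} and a \emph{strip}. Fix a Hamiltonian isotopy, compactly supported in the interior of $\Delta$, that carries the segment $\{-3/2\}\times[-3,3]$ into $\{\hat\theta=0\}$. Multiply its Hamiltonian by a radial cutoff in $w/\rho$ with small support. Let $\Psi_2$ be the resulting map. It commutes with the rotations of the planes $w_j$, and the part of its support over the strip lies in $\Omega$. The map
\[
G_2:=F^{-1}\Psi_2F\Psi_2^{-1}=\phi_v^{-1}\circ\phi_{v\circ\Psi_2^{-1}}
\]
is generated by $(v\circ\Psi_2^{-1}-v)\circ\phi_v^t$. This is $\rho^2$ times a function of $(\hat\theta,\hat Q,w/\rho)$ that is bounded in each $C^k$. In the strip it moves $u$ by a bounded amount.

Fragment $G_2$ into two layers. Over the strip we use functions of $u$. For $|u|\le u_0+C$ they are supported in intervals of large constant length, and beyond that the lengths grow geometrically up to order $N$. The last function on the left is extended by $1$ over the head. Only $O(\log N)$ pieces lie outside $\{|u|\le u_0+C\}$.

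With $\Phi=\Psi_1\Psi_2$, we have thus written
\[
G:=F^{-1}\Phi F\Phi^{-1}=G_1\circ\Psi_1G_2\Psi_1^{-1}
\]
as a product of three layers. Let $W$ be the union of the $W_j$ and of $\Delta\times\{|w|\le\rho\}$. It contains the supports of $\Phi$, of $F^{-1}\Phi F$ and of all the pieces.

\subsubsection{Separation}

\begin{lem}\label{sep}
Let $z\in W$, $z'\in W\cup L$ and $|a|\le200N$. If the projections of $f_0^az$ and $z'$ to $\C^n$ are at distance $\delta\le N^{-C}$, then $a=kq$ for an integer $k$, and $|F^kz-z'|\le\delta T^{o(1)}$. For two distinct resonances, the $f_0$-orbits of the sets $W$ are at distance at least $N^{-C}$.
\end{lem}

\begin{proof}
Suppose first that $|w_2|\le2N^{-10}$ at $z$. Then $z$ is at the beginning of the ray. By \eqref{vv} and \eqref{uj}, both $z$ and $z'$ are within $N^{-7}$ of $P$. So $ap/q$ is within $N^{-5}$ of an integer, and the first assertion follows.

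Otherwise, write $\approx$ for equality up to $N^{C'}(\delta+\sqrt\rho)$, with $C'$ independent of $C$. There is an integer $t=O(N^2)$ with $f_0^aD^{-t}z\approx z'$. For $j=2,3$ we have $\omega_j\approx b_ju$ modulo $\frac12$ at both points; on $L$ this holds with $u=0$. With $\sigma=u(z')-u(z)$ we get
\[
v'\sigma\approx a\nu-t,\qquad b_j\sigma\approx t\alpha_j\pmod{\tfrac12}.
\]
Multiply the second relation by $2p$. It shows that $2b_j(p\sigma-t)\approx n_j$ for integers $n_j=O(N^2)$. Hence $b_2n_3-b_3n_2\approx0$, and \eqref{dio} forces $n_2=n_3=0$. Thus $\sigma\approx t/p$. Since $v'=q\nu-p$, the first relation now gives $\nu(qt-ap)\approx0$, so $qt=ap$. This proves the first assertion.

For the second, note that $f_0$ preserves $Q$, $|w_2|$ and $|w_3|$. Two resonances whose sets $W$ reach a given depth have denominators $O(N)$ there, so their fractions $p/q$ differ by at least $cN^{-2}$. Where $|w_2|\ge N^{-10}$, the ratio $|w_3|/|w_2|$ equals $1+p/q$ up to $N^{-5}$. Where $|w_2|\le2N^{-10}$, the value $\nu(Q)$ equals $p/q$ up to $N^{-5}$.
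\end{proof}

By the lemma, the projections of $q$ consecutive \emph{floors} $f_0^kW$ are embedded and disjoint. Let $k_0=\lfloor q/2\rfloor$. Conjugate $f_0$ by the map that equals $f_0^k\Phi f_0^{-k}$ on the floor $k$, for $k_0-q<k\le k_0$. The result is $f_0\circ(f_0^{k_0}Gf_0^{-k_0})$. By sliding, we can distribute the factors of $G$, in their order, over the floors $q/4\le k\le3q/4$. We give one third of these floors to each layer. The pieces of a layer have disjoint supports, so they can be distributed independently, in the way described below.

Let $\Theta$ be the product of the resulting conjugacies over all the resonances of depth at least $m_1-1$. Their supports are disjoint, and finitely many of them meet a given compact range of depths.

\subsubsection{End of the proof of Proposition \ref{tubes}}

\emph{Proof of i).} Call a piece \emph{inner} if it lies beyond $|u|=u_0$, or if it meets some $W_j$ with $|\zeta^j|\le1/N_4$. Call it \emph{outer} otherwise.

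There is a tame number of inner pieces. Each is a standard map in the coordinates $(\theta,Q,w)$, $(u,v,w)$ or $(u,V,\tilde w)$, possibly conjugated by \eqref{core}. Put $\sigma=\max(\rho,|\zeta^j|)$, with $\sigma=\rho$ beyond $u_0$, and let $u_*$ be a value of $u$ on the piece. On the support of the piece, each of these coordinate changes is a composition of boundedly many affine maps and standard maps with areas $O(N\sigma^2)$:
\begin{itemize}
\item[-] the passage from $(V,\tilde w)$ to $(v,w)$ is $\phi_{(u-u_*)B}$ followed by a rotation, with $|b|\le2$; it can be cut off at the scales $1,\sigma^2,\sigma$ for $u,V,\tilde w$, and so can the flow in \eqref{core};
\item[-] after a linear shear and a rescaling, the passage from $(u-u_*,v)$ to $(\theta,Q)$ is $o(1)$-close to $(u,v)\mapsto(2u\sqrt v,\sqrt v)$ on a fixed rectangle in $\{v>0\}$; it extends to a compactly supported Hamiltonian map of the plane with uniform bounds, which we cut off radially in the other planes.
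\end{itemize}
So the piece is a product of boundedly many affine conjugates of standard maps, all supported within $N^C/N_4$ of $P$. We gather the inner pieces of a layer into one gate, placed on the middle floor of that layer. For $Z^0$ we take the ball of diameter $1/N_3$ about $P$. These gates form an admissible family of order $2$: the relevant iterates of the base points are $N^{-C}$ apart, and (A2) is clear.

Now take an outer piece, and let $M=\lfloor cq\nu/\eps^7\rfloor$ at its depth. Cut its isotopy into $M$ equal time steps. Fragment each step with mesh $C/M$. For a piece of $G_1$ we do this in the variables $(u,x/d_j)$, with four colors. For a piece coming from $G_2$ we do it in the variable $u$, before conjugating by $\Psi_1$. Each step moves these variables by $O(1/M)$, so the vector fields remain bounded in the rescaled variables of the new boxes. The factors are therefore standard maps, of amplitude $d_j\rho/M$ or $\rho^2/M$, with areas less than $1/N_7$. They are our gates, and their cells are the images of their boxes, made round in the auxiliary planes. We place the at most $4M$ successive layers on floors spaced by $3C_0\eps^7T$. They fit if $c$ is small. We check that this family is admissible of order $5$.

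Two cells whose slots share a floor are separated by $c/M$ in $u$, or by $cd_j/M$ in $x$. Near such cells, $u$ and $x$ are Lipschitz with constant $(N/|\zeta^j|)^C$. One unit of depth above $P$ and beyond, $1/|\zeta^j|$ is tame. So (A1) follows from \eqref{dj} and Lemma \ref{sep}.

On the floor $k$ we have $\theta=uv'(Q)+k\nu(Q)$. Across a cell, $u$ varies by $C/M$, which is a displacement along $X_V$. By \eqref{bb} and \eqref{horiz}, its length is at most $\eps^7T^{o(1)}$ and it contributes $o(\eps^7)$ to $\beta$. The coordinate $x$ varies by $Cd_j/M$. By \eqref{slow} and \eqref{uj}, this changes $m$ by at most $C/(\Lambda NM)$, and it changes $\theta$ by at most
\[
|qu+k|\,\nu\cdot\frac{C}{\Lambda NM}\le\frac{C\eps^7}{\Lambda}.
\]
The other coordinates vary by at most $N\sqrt\rho$, and their contribution is less than $1/N_7$. This proves (A2).

For (A3), freeze $\bar\nu=q\nu$ and $u_*=u$ at a point of the cell. In the coordinates $\bar\nu(u-u_*)$, $v/\bar\nu$, $V/\bar\nu$ the cell is small. By \eqref{bb}, the map \eqref{core} and the passage from $(V,\tilde w)$ to $(v,w)$ are tame in these coordinates. The map $(u,v)\mapsto((u-u_*)v'(Q),Q)$ is regular: it is tame once $u$ is rescaled by $1/\bar\nu$, $v$ by $v^j$, and the target accordingly, and $v$ varies by $O(v^j/M)$ on the cell. The remaining map is the shear by $(qu_*+k)\nu(Q)$, which is regular by the last displayed estimate. Dilations turn the rectangles of the box into squares. This proves (A3).

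All the slots are disjoint by Lemma \ref{sep}, since the pieces of one layer have disjoint supports.

\emph{Proof of ii).} On the floor $0$ we have $\Theta=\Phi$, and the other floors miss $L$. If a circle has $|\hat Q|\le3$ for one of our resonances, then $\Psi_2$ sends its point $\hat\theta=-3/2$ into $\Omega\cap\{u=0,w=0\}$. Then $\Psi_1$ sends it to a point of $L$ with $w=\zeta^l$. On any other circle, the point $\theta=0$ is fixed by $\Theta$. It is far enough from the base points because $Q_0-Q_*\ge\rho/N$.

\emph{Proof of iii).} Suppose that $f_0^jz$ is within $1/N_9$ of $f_0^aL$, where $z$ is in the support of a piece, $q/4\le j\le3q/4$ and $|a|\le2N$. By Lemma \ref{sep} we have $j-a=kq$ and
\[
|\theta(z)+kv'(Q(z))|\le N^C/N_9 .
\]
Thus $|a|\ge q/4$, so that $N\ge q/8$; also $|k|\le3N$. As $v'(Q_0)\ge\rho$, the inequality is impossible in the head of $\Delta$, where $|\theta|\ge C_3Nv'(Q_0)$. Elsewhere it gives $|u(z)|\le3N+1$. But $N\ge q/8$ means that $z$ is not at the end of the path. By \eqref{core} and \eqref{uj}, the pieces at this depth have $|u|\ge C_2N/2$, a contradiction. \qed

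\subsection{The case of the other circles}

Let $L'$ be the part of $L$ in the cusp, minus the balls of radius $\rho^2$ about the base points of all the resonances.

\begin{lem}\label{sep2}
If $z,z'\in L'$ and $0<|a|\le\frac52N$, then the projections of $f_0^az$ and $z'$ are at distance at least $N_8^{-3}$.
\end{lem}

\begin{proof}
Suppose that the distance is $\delta<N_8^{-3}$. Then $|a\nu(Q)-t|\le\delta T^{o(1)}$ for an integer $t\ne0$. So $Q$ is within $N\delta$ of a resonance. Moreover $|x_j\sin(2\pi t\alpha_j)|\le\delta T^{o(1)}$ for each $j$, and \eqref{dio} gives $|w|\le N^C\delta$. Hence $z\notin L'$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pull}]
Define depths $m_0=\mu_0<\mu_1<\cdots$ by $N(\mu_k)-N(\mu_{k-1})=C_4\eps^7T$, with the right side taken at $\mu_{k-1}$ and $C_4$ a large constant. Let $L_k$ be the part of $L$ with depth in $[\mu_{k-1},\mu_k]$. We have
\begin{equation}\label{slab}
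\mu_k-\mu_{k-1}\le C_4\eps^7T/(\Lambda N).
\end{equation}
Call a point of $L$ with $|w|\le CQ$ \emph{marked} in each of the following two cases:
\begin{itemize}
\item[-] $x_2\ge\eps^8/2$;
\item[-] $x_2\ge0$, $x_3=\dots=x_7=0$, the depth is at least $m_1$, and $Q$ is at distance at least $10\rho^2$ from each resonance.
\end{itemize}

A \emph{push} is the time-one map of a vector field on $L$ that is supported in a parallelepiped and is a nonnegative multiple of $\partial/\partial x_2$ or of $\partial/\partial Q$. It has a fixed profile relative to the parallelepiped. A \emph{stage} is a family of pushes whose parallelepipeds lie in $L'$ and are at mutual distances at least $N_8^{-3}$. The \emph{round} $k\ge2$ consists of boundedly many stages, in two groups.

The first group pushes the marked points of $L_k$ into $\{x_2\ge\eps^8\}$, in the direction of $x_2$. Its parallelepipeds have side of order $N_8^{-2}$ in $Q$ and sides of order $\eps^8$ in the other variables. Those that meet the axis are needed only over the values of $Q$ allowed in the second case above.

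The second group pushes these points into $L_{k-1}$, in the direction of $Q$. Its parallelepipeds lie in $\{x_2\ge0.9\eps^8\}$ and in $L_{k-1}\cup L_k\cup L_{k+1}$, and they have sides of order $\eps^8$ in the other variables.

Such rounds exist. Cover the points to be moved by the central parts of parallelepipeds from boundedly many lattices, and let each push carry its central part beyond the required threshold. All the pushes of one group move the same coordinate in the same direction, so a later push does not undo an earlier one. Marked points remain marked, and the depth never increases.

Extend each push to a Hamiltonian map $\psi$ that preserves $L$. For this, pair its vector field with the coordinates conjugate to those of $L$, and cut off in these coordinates and, radially, in the auxiliary planes. We choose the cutoffs so that all the rectangles of the box have area $N_{12}^{-2}$. Then $\psi$ is standard and is supported within $C/N_{12}$ of $L'$.

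Assign to the successive stages of the round $k$ decreasing integers $a$ between $N(\mu_{k-1})$ and $N(\mu_k)$. If $C_4$ is large, they can be taken $3C_0\eps^7T$ apart from each other and from the endpoints. Starting from $\Theta f_0\Theta^{-1}$, apply the conjugacies \eqref{tower} for the rounds $k,k-1,\dots,2$, in this order. By Lemma \ref{sep2} and Proposition \ref{tubes} iii), the sets $f_0^j(\operatorname{supp}\psi)$ used at each step are disjoint and miss all the gates created before. So \eqref{tower} applies with $f=f_0$, and each push creates two gates, on the floors $-a-1$ and $a$. Let $\Theta_k$ be the product of these conjugacies. On $L'$ it acts as the product of the pushes.

The gates of all the rounds form an admissible family of order $9$. Condition (A1) follows from Lemma \ref{sep2} and the spacing of the integers $a$. By \eqref{slab}, $Q$ varies on a cell by less than $T/N$, and $a\nu(Q)$ varies by at most $C\eps^7/\Lambda$. The other variables vary by $O(\eps^8)$. This gives (A2). It also shows that $f_0^a$ and $f_0^{-a-1}$ are regular on the box, which gives (A3). By Proposition \ref{tubes} iii), the slots miss those of the first two families.

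Do all this near each axis, and let $f_1=f_0\circ\prod g$ be the product over all the gates. We have $\Theta_{k+1}=\Theta_k\circ\Theta'$, where $\Theta'$ is supported at depth about $\mu_k$. So the maps $\Theta_k\Theta$ are eventually constant on each set of bounded depth. Their limit $\Psi$ is a symplectic embedding with $\Psi f_0=f_1\Psi$.

Let $z\ne0$ be a fixed point of $f_1^q$. For large $k$, the map $f_1$ agrees along the orbit of $z$ with the conjugate of $f_0$ by $\Theta_k\Theta$. So $z=\Theta_k\Theta(z_k)$, where $z_k\ne0$ is fixed by $f_0^q$. Such points have depth at most $\log(Cq)$. Hence $z=\Psi(z_k)$ for large $k$.

Finally, take an axial circle and the point of $L$ given by Proposition \ref{tubes} ii). If this point is marked, the rounds carry it to depth at most $\mu_1$. If it is not, its depth is less than $m_1$, and does not increase.
\end{proof}

\section{The case of Hamiltonian diffeomorphisms}\label{S4}

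\begin{proof}[Proof of Theorem \ref{conley}]
Let $g$ be the generating function given by Theorem \ref{main}, and let $\chi$ be a cutoff equal to $1$ near $0$. Since $g$ is flat at $0$, the function $\chi(z/s)g(z)$ tends to $0$ in $C^\infty$ as $s\to0$. For small $s$, its multiples by $t\in[0,1]$ generate by \eqref{gen} a compactly supported Hamiltonian isotopy. We place it in a Darboux chart. Its endpoint is as close to the identity as we wish and has the same germ at $0$ as $f$. So $0$ is not accumulated by periodic orbits.

It remains to see that $0$ is a symplectically degenerate maximum in the sense of \cite{Maz,Yan}. It is an isolated maximum of the generating function. In period $k$ the discrete action is
\[
\sum_{j\in\Z/k\Z}\big(\langle y_j,x_j-x_{j+1}\rangle+g(x_{j+1},y_j)\big).
\]
By Theorem \ref{main} iii), the origin is an isolated critical point. The Hessian there has nullity $2n$ and index $n(k-1)$. Near the origin, the action is negative at the nonzero points of the sum of the null space and the negative space. By the generalized Morse lemma, the local homology in degree $nk+n$ is therefore nontrivial, for every $k$. This is the defining property. The Floer theoretic definition is satisfied as well, because $Df(0)=\Id$ and the local Floer homology is, up to a shift of degree, the local Morse homology of $g$ \cite{GG10}.
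\end{proof}

\end{document}
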